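# Stable commutator length in hyperbolic groups can be irrational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari conjectured that stable commutator length is rational in every hyperbolic group. We disprove this. Every positive real algebraic number is the stable commutator length of an element of a torsion-free hyperbolic group, and transcendental values also occur. There is a single $C'(1/6)$ group in which it is undecidable whether the stable commutator length of a given element equals a given rational number. On the other hand, in every hyperbolic group stable commutator length can be computed to any prescribed precision.

## 1. Introduction

For $\gamma\in[G,G]$, let $\operatorname{cl}(\gamma)$ be the least number of commutators with product $\gamma$, and let $\operatorname{scl}(\gamma)=\lim \operatorname{cl}(\gamma^k)/k$.

### Previous results

Gromov [Gr, 6.C] asked whether scl is rational in finitely presented groups. Calegari [C2] proved that it is rational and computable in free groups. Chen [Ch] extended this to a class of graphs of groups that includes those with cyclic vertex and edge groups.

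Zhuang [Zh] found finitely presented groups with transcendental values. Fournier-Facio and Lodha [FL] found algebraic irrational values, lying in $\mathbb Q(\sqrt5)$, and asked whether every algebraic integer occurs in some finitely presented group. These examples are central extensions of groups acting on the circle and are not hyperbolic. Heuer [He] showed that the values on recursively presented groups are exactly the nonnegative right-computable numbers.

For hyperbolic groups the following has remained open.

**Conjecture** (Calegari, Kourovka Notebook [Ko, Problem 18.40]). *If $G$ is hyperbolic, then scl takes rational values on $[G,G]$.*

Computability has also been open, even for closed surface groups; see the introduction of [Ma].

### New results

**Theorem A.**

1. *For every real algebraic number $\alpha>0$ there are a torsion-free hyperbolic group $G$ and $s\in[G,G]$ with $\operatorname{scl}_G(s)=\alpha$.*
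2. *There are a torsion-free hyperbolic group $G$ and $s\in[G,G]$ with $\operatorname{scl}_G(s)$ transcendental.*

*These groups are fundamental groups of finite graphs of finitely generated free groups. In (2), and in (1) when $\alpha>5/4$, they have finite $C'(1/6)$ presentations.*

This disproves the conjecture and answers the question of [FL]. The $C'(1/6)$ examples are virtually special, hence linear over $\mathbb Z$, by [Wi, Ag].

**Theorem B.** *There are a torsion-free finitely presented $C'(1/6)$ group $\Gamma$ and a computable sequence $\gamma_N\in[\Gamma,\Gamma]$ such that*
$$\operatorname{scl}_\Gamma(\gamma_N)\le 41(N+3)+\tfrac12\qquad\text{for all }N\ge1,$$
*and the set of $N$ for which equality holds is undecidable.*

**Theorem C.** *For every hyperbolic group $G$ there is an algorithm which, given a word representing $w\in[G,G]$ and a rational $\varepsilon>0$, computes $\operatorname{scl}_G(w)$ to within $\varepsilon$.*

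Theorem C applies to closed surface groups, but we do not decide whether scl is rational there.

### Method

Our starting point is the work of Kawasaki, Kimura, Maruyama, Matsushita and Mimura [KKMMM]. They use invariant quasimorphisms to detect limits of normalised long words which become null in a larger group. We use limits of this kind to produce exact values.

We impose relations saying that $xs^{m_x}$ is a product of $g_x$ commutators, for each letter $x$ of an alphabet. We also make certain very long positive words conjugate to single letters. Each such word bounds $\operatorname{scl}(s)$ from above, up to a small error, by the ratio of its total $g$-weight to its total $m$-weight. These ratios can converge to an irrational number. The main work is the matching lower bound. It comes from an explicit invariant quasimorphism with exactly the required defect.

Theorems A and B also hold for the mixed length $\operatorname{scl}_{G,N}$ studied in [KKMMM]. Our groups surject onto $\mathbb Z$; let $N$ be the kernel. The identities $[\gamma,\gamma']=[\gamma,\gamma'\gamma]=[\gamma\gamma',\gamma']$ and the Euclidean algorithm turn every commutator into one with an entry in $N$. Hence $\operatorname{scl}_{G,N}=\operatorname{scl}_G$.

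## 2. Preliminaries

The defect of $f\colon G\to\mathbb R$ is $D(f)=\sup|f(\gamma)+f(\gamma')-f(\gamma\gamma')|$. We use the following facts from [C1, Chapter 2].

* **(F1)** If $D(f)<\infty$, the homogenisation $\bar f(\gamma)=\lim f(\gamma^k)/k$ satisfies $|\bar f-f|\le D(f)$ and $D(\bar f)\le 2D(f)$. A homogeneous quasimorphism is conjugation invariant, and on commutators it is bounded by its defect.
* **(F2)** scl extends to a seminorm on null-homologous real chains, modulo conjugation and the relations $\gamma^k=k\gamma$. For a chain $\sum\gamma_i$ it is the infimum of $-\chi^-(S)/2k$ over compact oriented surfaces $S$ mapping to a $K(G,1)$ whose boundary wraps $k$ times around each $\gamma_i$. Here $\chi^-$ ignores spheres and discs.
* **(F3)** The free group on $a_1,b_1,\dots,a_g,b_g$ has a homogeneous quasimorphism of defect $1$ with value $2g-1$ on $\prod[a_i,b_i]$.
* **(F4)** If $\gamma,\gamma'\in[G,G]$ have infinite order, then $\operatorname{scl}_{G*\langle\omega\rangle}(\gamma\omega\gamma'\omega^{-1})=\operatorname{scl}_G(\gamma+\gamma')+\frac12$.
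* **(F5)** For $w\in[G,G]$ we have $4\operatorname{scl}(w)=\sup\{\bar f(w):D(f)\le1\}$. This is the filling-norm form of Bavard duality [Ba].

The next lemma is a standard cutting argument; compare [CH].

**Lemma 1.** *Let $G$ be the fundamental group of a finite graph of finitely generated free groups. Suppose each vertex group $G_v$ carries a homogeneous quasimorphism $\Psi_v$ of defect at most $2$, and that the two pullbacks to each edge group agree. If $\gamma_1,\dots,\gamma_r$ are nontrivial elements of $G_v\cap[G,G]$, then*
$$\operatorname{scl}_G\Big(\sum\gamma_i\Big)\ge\frac14\sum\Psi_v(\gamma_i).$$

*Proof.* Take $S$ as in (F2), without spheres or discs, mapping to the associated graph of spaces. Make the map transverse to the edge spaces, so that their preimage is a union of circles. Since edge groups inject, circles bounding discs in $S$ can be removed by redefining the map on those discs.

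Cut along the remaining circles. Each piece $S'$ maps into a vertex space and has $\chi(S')\le0$. Suppose $S'$ has genus $g$ and $b\ge1$ boundary components. A product of conjugates of its boundary elements is then a product of $g$ commutators. By (F1), the sum of the values of the vertex quasimorphism on $\partial S'$ is at most $2(2g+b-2)=-2\chi(S')$.

Add these inequalities. Each cutting circle occurs twice with opposite orientations, so its contributions cancel. Thus $k\sum\Psi_v(\gamma_i)\le-2\chi(S)$. ∎

## 3. The groups

Let $X$ be a finite alphabet. A *positive word* is a word in $X$ without inverses. Subwords are always contiguous.

A *transducer* is a finite directed graph $Y$, possibly disconnected, in which each edge $e$ has an *input* $\tau(e)\in X$ and a *block* $\varphi(e)$, which is a positive word. We require:

* **(T1)** Distinct edges with the same initial vertex, or the same terminal vertex, have different inputs.
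* **(T2)** Each block has length at least $16$. Every subword of $\varphi(e)$ of length at least $|\varphi(e)|/8$ occurs exactly once in the list of all blocks.

Extend $\tau$ and $\varphi$ multiplicatively to edge paths. Condition (T2) is easy to arrange.

**Lemma 2.** *For every $R$ there is $K$ with the following property. Let $\mathtt a,\mathtt b\in X$ be distinct, let $y_1,\dots,y_R$ be words in $X\setminus\{\mathtt a,\mathtt b\}$, and let $A_i,B_i\ge K$. One can insert $A_i$ letters $\mathtt a$ and $B_i$ letters $\mathtt b$ into $y_i$ so that the resulting words $f_1,\dots,f_R$ satisfy (T2).*

*Proof.* Write $B_i=\sum_{j=1}^{20}k_{ij}$, where $k_{ij}=B_i/20+O(R)$ and all $20R$ numbers are positive and distinct. To do this, split $B_i$ into ten nearly equal parts, and split each part into two distinct numbers not used before. Each number already used rules out at most one such splitting.

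Cut $\mathtt a^{A_i-40}y_i$ into twenty nearly equal pieces $z_{ij}$, and put
$$f_i=\prod_{j=1}^{20}\big(\mathtt a\,\mathtt b^{k_{ij}}\mathtt a\,z_{ij}\big).$$
For large $K$, each factor has length at most $|f_i|/16$. A subword of length at least $|f_i|/8$ therefore contains some $\mathtt a\mathtt b^{k_{ij}}\mathtt a$, and this word occurs only once in the list. ∎

Fix a transducer, integers $m_x\ge1$ and $g_x\ge2$ for $x\in X$, and an integer $g_0\ge2$. For $x\in X\cup\{0\}$, introduce $2g_x$ *surface generators*, and let $W_x$ be the standard product of $g_x$ commutators in them. Let $G$ be generated by $X$, a letter $s$, the surface generators, and a letter $t_y$ for each vertex $y$ of $Y$, subject to
$$
t_{e^-}\,\tau(e)\,t_{e^+}^{-1}=\varphi(e),\qquad xs^{m_x}=W_x,\qquad s=W_0. \tag{1}
$$
Here $x$ ranges over $X$, and $e$ ranges over the edges of $Y$, running from $e^-$ to $e^+$. Let $H$ be the free group on $X\cup\{s\}$.

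For a nonempty directed path $p$, a *trimming* of $\varphi(p)$ is obtained by deleting a prefix shorter than an eighth of the first block and a suffix shorter than an eighth of the last block.

Now let $p$ be any reduced edge path. Write it as an alternating product of maximal directed subpaths $q_i$ and inverses of such subpaths. By (T1), the word $\tau(p)$ is reduced. In $\varphi(p)$, cancellation occurs only where the direction changes, and by (T2) less than an eighth of either adjacent block cancels. Hence:

> **(∗)** The reduced form of $\varphi(p)$ is obtained from $\tau(p)$ by replacing each $\tau(q_i)$ with a trimming of $\varphi(q_i)$.

**Lemma 3.** *The group $G$ is the fundamental group of a finite graph of finitely generated free groups, with $H\le[G,G]$ as a vertex group. It is torsion-free and hyperbolic. If $4g_x\ge5m_x$ for all $x\in X$, then presentation (1) satisfies $C'(1/6)$.*

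*Proof.* Attach $Y\times[0,1]$ to a rose for $H$ along $\tau$ and $\varphi$. Both maps are $\pi_1$-injective on every component, by (T1) and (∗). For each $x\in X\cup\{0\}$, attach a rose on the corresponding surface generators by a cylinder realising the relation for $W_x$. This graph of spaces has fundamental group $G$. So $G$ is torsion-free and contains $H$, and (1) shows that $H\le[G,G]$.

We now list the pieces. In the relator $t_{e^-}\tau(e)t_{e^+}^{-1}\varphi(e)^{-1}$, neither $t_{e^-}\tau(e)$ nor $\tau(e)t_{e^+}^{-1}$ is a piece, by (T1) and inspection of signs. By (T2), every piece other than the single letter $\tau(e)$ consists of fewer than $|\varphi(e)|/8$ letters of $\varphi(e)^{-1}$ and at most one $t$-letter. Thus every piece has length less than $(|\varphi(e)|+3)/6$.

In the other relators, neither $xs$ nor any two-letter subword involving a surface generator is a piece. Their pieces are therefore single letters and powers of $s$. Each of these relators contains at least eight surface letters.

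So (1) satisfies $C(7)$, and $G$ is hyperbolic [GS]. If $4g_x\ge5m_x$, then $6m_x<1+m_x+4g_x$, which gives $C'(1/6)$. ∎

Extend $x\mapsto m_x$ and $x\mapsto g_x$ additively to functions $m$ and $g$ on positive words.

**Lemma 4 (upper bounds).** *For every nonempty positive word $w$,*
$$\operatorname{scl}_G\big(w+m(w)s\big)\le g(w).$$
*If $w_j$ are positive words, each conjugate in $G$ to a letter of $X$, and $|w_j|\to\infty$, then*
$$\operatorname{scl}_G(s)\le\liminf_j g(w_j)/m(w_j).$$

*Proof.* Substitute $x=W_xs^{-m_x}$ into $w$ and move the powers of $s$ to the right. This writes $ws^{m(w)}$ as a product of $g(w)$ commutators. The resulting surface has genus $g(w)$ and two boundary components, which gives the first claim. If $w$ is conjugate to $x$, then $\operatorname{cl}(s^{m(w)})\le g(w)+\operatorname{cl}(x)$, which gives the second. ∎

The conjugacies we need come from (1): if $p$ is a closed path in $Y$, then $\varphi(p)$ is conjugate to $\tau(p)$.

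## 4. An invariant quasimorphism with sharp defect

The *middle letter* of a block of length $L$ is the letter in position $\lceil L/2\rceil$. The two *halves* of the block are the prefix ending with this letter and the suffix beginning with it.

Fix a set of positive words, called *seeds*, which contains every letter and in which no word contains a half of a block. Let $\mathcal L_0$ be the set of subwords of seeds. Let $\mathcal L_{j+1}$ be the set of subwords of words $\varphi(p)$, where $p$ is a directed path with $\tau(p)\in\mathcal L_j$. Words in $\bigcup_j\mathcal L_j$ are *legal*. Throughout, put $\beta=1/20$.

**Proposition 5 (lower bound).** *Let $0<\alpha\le g_0-\frac12$, and put $\ell(v)=\alpha m(v)-g(v)$. Suppose that $\ell(v)\le\beta$ for every legal word $v$. Then $\operatorname{scl}_G(s)\ge\alpha$.*

*Moreover, if all positive powers of a nonempty positive word $w$ are legal, then $\operatorname{scl}_G(w+Ms)\ge\alpha M$ for every integer $M\ge1$.*

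The proof has four steps.

### Step 1. An invariant length

Let $n(v)$ be the least number of legal words whose concatenation is the positive word $v$. Subwords of legal words are legal. So $n$ does not increase on passing to subwords, and
$$
n(u)+n(v)-1\le n(uv)\le n(u)+n(v). \tag{2}
$$

**Lemma 6.** *If $p$ is a nonempty directed path and $v$ is a trimming of $\varphi(p)$, then $n(v)=n(\tau(p))$.*

*Proof.* A factorisation of $\tau(p)$ into legal words gives one of $\varphi(p)$. Hence $n(v)\le n(\tau(p))$.

For the converse, we first show that a half of $\varphi(e)$ can occur in a concatenation of blocks only in its standard position in a copy of $\varphi(e)$. The occurrence cannot contain a whole block, because that block would then occur twice in the list. So it meets at most two blocks. One of them contains at least $|\varphi(e)|/4$ of its letters, and (T2) identifies that block and the position.

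Now factor $v$ into $n(v)$ legal words. Each factor $u$ contains the middle letters of the blocks of a subpath $q$ of $p$, possibly empty. These subpaths concatenate to $p$, so it suffices to show that each $\tau(q)$ is legal.

This is clear if $q$ has at most one edge. Otherwise $u$ contains every half-block between the first and last of those middle letters. In particular $u\notin\mathcal L_0$, so $u$ is a subword of some $\varphi(p')$ with $\tau(p')$ legal. All those half-blocks are in standard position in $\varphi(p')$. Hence $q$ is a subpath of $p'$, and $\tau(q)$ is legal. ∎

### Step 2. A superadditive correction

The hypothesis gives $\ell(v)\le\beta n(v)$ for all positive $v$. For nonempty $v$, define
$$
h(v)=\max_{v=v_1\cdots v_k}\ \sum_{i=1}^k\max\{\ell(v_i),\ \beta(n(v_i)-2)\},
$$
where the outer maximum is over all factorisations into nonempty words. Then
$$
h(uv)\ge h(u)+h(v),\qquad h(v)\ge\ell(v),\qquad \beta n(v)-2\beta\le h(v)\le\beta n(v). \tag{3}
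$$

Only the last inequality needs proof. In an optimal factorisation, suppose $j$ factors are scored by $\beta(n-2)$ and the rest by $\ell$. Merge adjacent factors scored by $\ell$, keeping their total score. At most $2j+1$ factors remain, so (2) gives $\sum n(v_i)\le n(v)+2j$. The total score is at most $\beta\sum n(v_i)-2\beta j\le\beta n(v)$.

### Step 3. The quasimorphism

A *run* in a reduced word of $H$ is a maximal subword which is a positive word in $X$ or the inverse of one. Give a positive run $v$ the value
$$
\operatorname{val}(v)=\begin{cases}h(v)&\text{if it is adjacent to a letter }s^{\pm1},\\ \beta n(v)&\text{otherwise.}\end{cases}
$$
Give a negative run $v^{-1}$ the value $-\operatorname{val}(v)$, using the same rule. The value depends on the context, but always
$$
\beta n(v)-2\beta\le h(v)\le\operatorname{val}(v)\le\beta n(v). \tag{4}
$$

Let $\eta(w)$ be the sum of the values of the runs of $w$. Let $\rho(w)$ be the number of subwords $xs$ or $sx$ with $x\in X$, minus the number of their inverses. This is a counting function in the sense of Brooks [Br]. Put
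$$\theta=\rho+4\eta.$$
All three functions change sign under inversion.

**Lemma 7.** $D(\theta)\le1$.

*Proof.* Triangles in the Cayley tree are tripods. So it suffices to bound
$$
\delta\theta=\theta(w_1^{-1}w_2)+\theta(w_2^{-1}w_3)+\theta(w_3^{-1}w_1)
$$
for reduced words $w_1,w_2,w_3$, possibly empty, no two of which begin with the same letter. Define $\delta\rho$ and $\delta\eta$ in the same way. Permuting the $w_i$ changes at most the sign.

All contributions cancel except those from initial runs of the $w_i$ and from two-letter subwords crossing the centre of the tripod. Say that $w_i$ has type $+$, $-$, $s$ or $\varnothing$ according as it begins with a positive run, begins with a negative run, begins with $s^{\pm1}$, or is empty. Write initial positive runs as $v,v'$ and an initial negative run as $u^{-1}$.

*Types $(-,+,s)$.* Here $\delta\rho=-1$, whether $w_3$ begins with $s$ or with $s^{-1}$. By (2)–(4),
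$$\delta\eta=\operatorname{val}(uv)-h(u)-h(v)\in[0,4\beta].$$
So $-1\le\delta\theta\le-1+16\beta$.

*Types $(\pm,s,s)$.* Here $|\delta\rho|=1$ and $\delta\eta=0$.

*Types $(+,s,\varnothing)$.* Here $\delta\rho\in\{-1,0\}$ and $\delta\eta=\operatorname{val}(v)-h(v)\in[0,2\beta]$. For types $(-,s,\varnothing)$ both signs are reversed.

In each of these cases $|\delta\theta|\le1$. In every remaining case $\delta\rho=0$, so it suffices to show that $|\delta\eta|\le5\beta=\frac14$.

*Types $(-,+,+)$.* We have
$$\delta\eta=\operatorname{val}(uv)-\operatorname{val}(v)+\operatorname{val}(v')-\operatorname{val}(uv').$$
By (2), both $n(uv)-n(v)$ and $n(uv')-n(v')$ lie in $\{n(u)-1,n(u)\}$. Then (4) gives $|\delta\eta|\le\beta+4\beta$. Types $(+,-,-)$ are symmetric.

*Types $(-,+,\varnothing)$.* Here $\delta\eta=\operatorname{val}(uv)-\operatorname{val}(u)-\operatorname{val}(v)\in[-3\beta,4\beta]$.

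*Types $(+,+,s)$ and $(-,-,s)$.* Here $\delta\eta$ is a difference of two numbers of the form $\operatorname{val}(v)-h(v)$, so $|\delta\eta|\le2\beta$.

The only other possibilities are $(+,+,+)$, $(-,-,-)$, $(+,+,\varnothing)$, $(-,-,\varnothing)$, $(s,s,\varnothing)$, and triples with at least two empty words. For these, $\delta\eta=0$. ∎

### Step 4. Proof of Proposition 5

Let $\sigma\colon H\to\mathbb Z$ be the exponent sum of $s$, and put
$$\Psi=4\alpha\sigma-\bar\theta.$$
By Lemma 7 and (F1), $\Psi$ is a homogeneous quasimorphism of defect at most $2$. We check the compatibility required by Lemma 1.

In a word without $s^{\pm1}$, every run is scored by $\pm\beta n$. So (∗) and Lemma 6 give $\theta(\varphi(p))=\theta(\tau(p))$ for every reduced edge path $p$. Applying this to the reduced powers of a closed path gives $\Psi(\varphi(p))=\Psi(\tau(p))$. This handles the edge groups coming from $Y$.

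Directly from the definitions,
$$
\Psi(s)=4\alpha,\qquad \Psi(xs^{m_x})=4\alpha m_x-2-4h(x).
$$
By (3), $\alpha m_x-g_x\le h(x)\le\beta$. Hence
$$-2-4\beta\le\Psi(xs^{m_x})\le4g_x-2.$$
Thus $|\Psi(xs^{m_x})|\le4g_x-2$, and also $|\Psi(s)|\le4g_0-2$. By (F3), each remaining vertex group has a homogeneous quasimorphism of defect at most $2$ with the required value on $W_x$ or $W_0$.

Lemma 1 now gives $\operatorname{scl}_G(s)\ge\alpha$. If all positive powers of $w$ are legal, then $\theta(w^k)=4\beta$ for all $k\ge1$, so $\Psi(w)=0$. Lemma 1 then gives $\operatorname{scl}_G(w+Ms)\ge\alpha M$. ∎

### Tiles

In the next two sections the seeds are just the letters. A *tile of height $0$* is a letter. A *tile of height $j+1$* is a word $\varphi(p)$, where $p$ is a directed path and $\tau(p)$ is a tile of height $j$. Let $\Lambda$ be the greatest length of a block.

**Lemma 8.** *If the seeds are the letters, then every legal word is a concatenation of tiles, with at most $2\Lambda$ tiles of each height.*

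*Proof.* Induct on $j$ for words in $\mathcal L_j$; the case $j=0$ is clear. A word in $\mathcal L_{j+1}$ has the form $u\varphi(q)u'$, where $|u|,|u'|\le\Lambda$ and $q$ is empty or has $\tau(q)\in\mathcal L_j$. Decompose $\tau(q)$ into tiles and split $q$ accordingly. This decomposes $\varphi(q)$ into tiles with all heights raised by one. The letters of $u$ and $u'$ are the tiles of height $0$. ∎

## 5. Algebraic values

We prove Theorem A(1), using the familiar fact that Pisot substitutions have bounded discrepancy.

Let $\mathbb K\subset\mathbb R$ be a number field of degree $d\ge2$ containing $\alpha$. Let $\sigma_1,\dots,\sigma_d$ be its complex embeddings, with $\sigma_1$ the inclusion. Write $\mathbb K\otimes\mathbb R=\mathbb R\times V$, where the first coordinate is $\sigma_1$.

Choose a $\mathbb Q$-basis $e_1,\dots,e_d$ of $\mathbb K$, consisting of positive numbers, such that $(1,0)$ is a combination of the $e_i$ with positive coefficients. Such a basis exists because $\mathbb K$ is dense in $\mathbb R\times V$: perturb the vertices of a simplex surrounding $(1,0)$ in $\{1\}\times V$. Put $\mathcal M=\sum\mathbb Ze_i$.

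The ring $\{\lambda\in\mathbb K:\lambda\mathcal M\subset\mathcal M\}$ is an order. By Minkowski's theorem it contains some $\lambda\ne0$ with $|\sigma_i(\lambda)|<1$ for all $i\ge2$. Its norm is a nonzero integer, so $|\lambda|>1$. After squaring we may assume $\lambda>1$.

As $k\to\infty$, the vectors $\lambda^ke_i$ go to infinity in the direction $(1,0)$. So all their coordinates in our basis tend to $+\infty$. Replace $\lambda$ by a power for which all coordinates of all $\lambda e_i$ exceed the constant of Lemma 2 for $R=d$.

Let $X=\{x_1,\dots,x_d\}$, and extend $\nu(x_i)=e_i$ additively to positive words. Let $Y$ have one vertex and one loop with input $x$ for each $x\in X$. Lemma 2 provides blocks with $\nu(\varphi(x))=\lambda\nu(x)$. The tiles are the words $\varphi^j(x)$, and $\nu(\varphi^j(x))=\lambda^j\nu(x)$.

Choose a positive integer $q$ such that the trace is integral on $q\mathcal M$ and on $q\alpha\mathcal M$. For a large integer $k$, put
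$$
m_x=\operatorname{Tr}\big(q\lambda^k\nu(x)\big),\qquad g_x=\operatorname{Tr}\big(q\alpha\lambda^k\nu(x)\big),\qquad g_0=\lceil\alpha\rceil+2.
$$
As $k\to\infty$, the integers $m_x$ and $g_x$ tend to $+\infty$, and $g_x/m_x\to\alpha$. The terms for $\sigma_1$ cancel in $\ell$, leaving
$$
\ell(\varphi^j(x))=q\sum_{i\ge2}\big(\alpha-\sigma_i(\alpha)\big)\,\sigma_i(\lambda)^{j+k}\,\sigma_i(\nu(x)).
$$
Hence $|\ell(\varphi^j(x))|\le C\kappa^{j+k}$, where $C$ and $\kappa<1$ are independent of $j$ and $k$.

By Lemma 8, $\ell\le2\Lambda C\kappa^k/(1-\kappa)$ on legal words. For large $k$ this is at most $\beta$, and Proposition 5 gives $\operatorname{scl}_G(s)\ge\alpha$.

The words $\varphi^j(x)$ are conjugate to $x$, and their ratios $g/m$ tend to $\alpha$. Lemma 4 gives $\operatorname{scl}_G(s)\le\alpha$. Lemma 3 gives the remaining assertions. ∎

## 6. A transcendental value

We prove Theorem A(2). The transducer will have two rules, $P$ and $R$. A divisibility test will force the uses of $R$ to be very sparse.

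### The transducer

Let $X$ consist of $\mathtt a,\mathtt b,\mathtt c,\mathtt d$, the symbol $\#$, and two brackets $\langle$ and $\rangle$. The graph $Y$ has two components $Y_P$ and $Y_R$, each with vertices $0$ and $1$. In each component:

* the input $\mathtt d$ labels the edges $0\to1$ and $1\to0$;
* the input $\#$ labels a loop at $0$ only;
* every other letter labels a loop at each vertex.

Condition (T1) holds. Assign each edge a *payload* as follows.

| input | payload in $Y_P$ | payload in $Y_R$ |
|---|---|---|
| $\mathtt a$ or $\mathtt b$ | empty | $\langle\mathtt c\rangle$ |
| $\langle$ | $\langle\mathtt c$ | $\langle\mathtt c\rangle\#$ |
| $\mathtt c$ | $\mathtt c$ | $\langle\mathtt c\rangle\mathtt d$ |
| $\rangle$ | $\rangle$ | $\langle\mathtt c\rangle\#$ |
| $\#$ | $\#$ | $\langle\mathtt c\rangle$ |
| $\mathtt d$, from $0$ to $1$ | empty | $\langle\mathtt c\rangle$ |
| $\mathtt d$, from $1$ to $0$ | $\mathtt d$ | $\langle\mathtt c\rangle$ |

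Let $\nu(v)=(\nu_1(v),\nu_2(v))^T$, where $\nu_2$ counts the letters $\mathtt b$ and $\nu_1$ counts all other letters. For a large integer $N$, put
$$
M_R=\begin{pmatrix}N&1\\1&0\end{pmatrix}^4,\qquad M_P=\begin{pmatrix}N+1&1\\1&0\end{pmatrix}^4.
$$
All entries of these matrices tend to infinity with $N$. By Lemma 2, we can insert letters $\mathtt a,\mathtt b$ into the payloads to obtain blocks satisfying (T2), with $\nu(\varphi(e))=M_I\nu(\tau(e))$ for $e$ in $Y_I$.

Both matrices have determinant $1$, so they act on slopes $\nu_1/\nu_2\in[0,\infty]$ by increasing Möbius maps. The image of $M_R$ lies in $(N,N+1)$, and that of $M_P$ lies in $(N+1,N+2)$.

### Addresses

A tile of height $j$ is obtained from a letter $x$ by applying rules $I_j,\dots,I_1$, in that order. Call $(I_1,\dots,I_j)$ its *address*. Its vector is $M_{I_1}\cdots M_{I_j}\nu(x)$.

Define
$$k_1=1,\qquad k_2=2,\qquad k_{i+1}=k_i+2^{k_i-k_{i-1}}.$$
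Let $I^*$ be the infinite sequence with $R$ in the positions $k_i$ and $P$ elsewhere.

**Lemma 9.** *Every prefix of $I^*$ is the address of a tile conjugate to $\mathtt a$. If the address of a tile is not a prefix of $I^*$, then at the first difference it has $P$ where $I^*$ has $R$.*

*Proof.* The *first track* of a word is its subsequence of brackets and letters $\mathtt c$. The *second track* is its subsequence of letters $\#$ and $\mathtt d$. The table gives three facts.

* Rule $R$ always produces first track $(\langle\mathtt c\rangle)^r$ for some $r\ge1$.
* If the first track is $(\langle\mathtt c^D\rangle)^r$, then $P$ changes it to $(\langle\mathtt c^{D+1}\rangle)^r$, while $R$ produces second track $(\#\mathtt d^D\#)^r$.
* A word with second track $(\#\mathtt d^D\#)^r$, $r\ge1$, is the input of a directed path in either component exactly when $D$ is even. The path is then closed at $0$, and rule $P$ halves $D$.

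Suppose $k<k'<k''$ are consecutive positions of $R$ in an address. After step $k'$ the second track is $(\#\mathtt d^{k''-k'}\#)^r$ with $r\ge1$. The exponent is then halved $k'-k-1$ times, and it must still be even at step $k$. So these steps can be carried out exactly when
$$
2^{k'-k}\ \text{ divides }\ k''-k'. \tag{5}
$$

Every prefix of $I^*$ satisfies (5), and every nonempty one has $I_1=R$. Start from $\mathtt a$. The second track stays empty until $R$ has been applied twice, and a word with empty second track can be read along a closed path at $0$. After that, (5) allows every step along a closed path. This proves the first assertion.

Suppose the first difference were an $R$ in a position $k$ with $k_i<k<k_{i+1}$. Then $i\ge2$, and (5) would make $k_{i+1}-k_i$ divide $k-k_i$. This is impossible. ∎

### The value

Let $\xi$ be the continued fraction obtained from $I^*$ by replacing each $R$ with four partial quotients $N$, and each $P$ with four partial quotients $N+1$. Put $\ell_0=\xi\nu_2-\nu_1$.

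If the address of a tile of height $j\ge1$ is a prefix of $I^*$, then its vector consists of the numerator and denominator of a convergent of $\xi$. So $|\ell_0|\le1/\nu_2\le2^{-j}$ on that tile. By Lemma 9, every other tile of positive height has slope greater than $\xi$, so $\ell_0<0$ on it. On letters, $\ell_0\le\xi$. By Lemma 8, $\ell_0\le2\Lambda(\xi+1)$ on legal words.

Let $Q$ be a large power of $M_P$, and put
$$
(g_x,m_x)^T=Q\nu(x),\qquad \alpha=\frac{Q_{11}\xi+Q_{12}}{Q_{21}\xi+Q_{22}},\qquad g_0=\lceil\alpha\rceil+2.
$$
Since $\det Q=1$,
$$\ell=\alpha m-g=\frac{\ell_0}{Q_{21}\xi+Q_{22}}.$$
For a large enough power, this is at most $\beta$ on legal words. Proposition 5 gives $\operatorname{scl}_G(s)\ge\alpha$. Lemma 4, applied to the tiles in the first assertion of Lemma 9, gives equality. Since $g_x/m_x>N$, the presentation satisfies $C'(1/6)$.

It remains to show that $\xi$, and hence $\alpha$, is transcendental. We use Maillet's classical argument for quasi-periodic continued fractions. Let $\zeta$ be the quadratic irrational with all partial quotients $N+1$, and put $\xi_i=M_{I^*_1}\cdots M_{I^*_{k_i}}(\zeta)$. Then $\xi_i$ is quadratic, with logarithmic height $O(k_i)$. The continued fractions of $\xi_i$ and $\xi$ are different, but agree for $4(k_{i+1}-1)$ terms. Thus
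$$0<|\xi-\xi_i|\le2^{1-k_{i+1}}.$$
If $\xi$ were algebraic, Liouville's inequality would give $|\xi-\xi_i|\ge e^{-Ck_i}$ for some constant $C$. But induction gives $k_i\ge2k_{i-1}$, so $k_{i+1}\ge2^{k_i/2}$. This is a contradiction. ∎

## 7. Undecidability

We prove Theorem B. We use the following form of results of Minsky [Mi] and Conway [Co]. There are an integer $q\ge2$, a set of *halting* residues in $\{0,\dots,q-1\}$, and integers $A_r,B_r\ge0$ for the other residues $r$, such that for the partial function
$$f(qk+r)=A_rk+B_r$$
it is undecidable whether the orbit of a given $N\ge1$ reaches a halting residue. To obtain $f$, encode a configuration of a universal two-counter machine as $2^i3^j$ times a prime recording its state.

### The group

Let $X$ consist of $\mathtt a,\mathtt b,\mathtt c,\mathtt z$ and the two brackets. For each residue $r$, take a component $Y_r$ with vertex set $\mathbb Z/q$. When $r$ is not halting, it has the following edges:

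* loops with inputs $\mathtt a$ and $\mathtt b$ at every vertex, with empty payload;
* a loop at $0$ with input $\langle$ and payload $\langle$;
* edges $i\to i+1$ with input $\mathtt c$, with payload $\mathtt c^{A_r}$ if $i=q-1$ and empty payload otherwise;
* an edge $r\to0$ with input $\rangle$ and payload $\mathtt c^{B_r}\rangle$.

When $r$ is halting, use the same edges and inputs. Give the edge with input $\rangle$ the payload $\mathtt z$, and make all other payloads empty. Condition (T1) holds. Turn the payloads into blocks using Lemma 2.

The *skeleton* of a word is obtained by deleting $\mathtt a$ and $\mathtt b$. A word with skeleton $\langle\mathtt c^{N}\rangle$ can be read in $Y_r$ exactly when $N\equiv r$, and the path is then closed. The output has skeleton $\mathtt z$ if $r$ is halting, and $\langle\mathtt c^{f(N)}\rangle$ otherwise.

Put $\alpha=41/20$ and $g_0=3$. Set $(g_x,m_x)=(41,20)$ for $x\ne\mathtt z$, and $(g_{\mathtt z},m_{\mathtt z})=(2,1)$. Then $\ell(v)$ is $\beta$ times the number of letters $\mathtt z$ in $v$. By Lemma 3, the resulting group $G$ is $C'(1/6)$. Iterating the loops with inputs $\mathtt a,\mathtt b$ and applying Lemma 4 gives $\operatorname{scl}_G(s)\le\alpha$.

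Given $N$, put
$$w=\langle\mathtt c^N\rangle,\qquad M=m(w)+20=20(N+3).$$
By Lemma 4,
$$\operatorname{scl}_G(w+Ms)\le g(w)+20\alpha=\alpha M.$$
We show that equality holds exactly when the orbit of $N$ never halts.

### If the orbit halts

Then $w$ is conjugate to a positive word $w'$ with skeleton $\mathtt z$, so $g(w')=\alpha m(w')-\beta$. Choose a rational $\varepsilon\in(0,1)$ with $\varepsilon m(w')\le20$. As chains modulo conjugation,
$$
w+Ms=(1-\varepsilon)\big(w+m(w)s\big)+\varepsilon\big(w'+m(w')s\big)+\kappa s
$$
for some $\kappa\ge0$. Lemma 4 and the triangle inequality give $\operatorname{scl}_G(w+Ms)\le\alpha M-\varepsilon\beta$.

### If the orbit never halts

Take as seeds the letters and all positive powers of $w$. These are valid seeds, because each half of a block constructed in Lemma 2 contains both $\mathtt a$ and $\mathtt b$. The choice of seeds affects only the quasimorphism, and does not change $G$.

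Call a positive word *good* if it satisfies two conditions:

* it contains at most one $\mathtt z$;
* between any two consecutive letters $\rangle$, its skeleton reads $\langle\mathtt c^{N'}$ for some $N'$ in the orbit of $N$.

Seeds are good, and subwords of good words are good. Suppose $p$ is a directed path in $Y_r$ and $\tau(p)$ is good.

If $\tau(p)$ has at most one $\rangle$, then $\varphi(p)$ has at most one letter from $\{\rangle,\mathtt z\}$, so it is good. Otherwise $p$ reads at least one complete stretch $\langle\mathtt c^{N'}\rangle$ with $N'$ in the orbit, and every such stretch has $N'\equiv r$. Hence $r$ is not halting. The output contains no $\mathtt z$, and each $N'$ is replaced by $f(N')$. Again $\varphi(p)$ is good.

So every legal word is good and has $\ell\le\beta$. Proposition 5 gives $\operatorname{scl}_G(w+Ms)\ge\alpha M$.

Finally, let $\Gamma=G*\mathbb Z$ with new generator $\omega$, and put $\gamma_N=w\omega s^M\omega^{-1}$. Since $\alpha M=41(N+3)$, Theorem B follows from (F4). ∎

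## 8. Approximation in every hyperbolic group

We prove Theorem C. Since scl vanishes on virtually cyclic groups, assume that $G$ is non-elementary. Fix a word metric $d$, with word length $|\cdot|$ and balls $B_R$. In this section $[x,y]$ denotes a word geodesic. The letter $C$ denotes constants depending only on $G$ and the fixed metrics.

### Reduction to a finite linear program

Call $f$ *odd* if $f(\gamma^{-1})=-f(\gamma)$. For $w\in[G,G]$, let $V(w)$ be the supremum of $f(w)$ over odd $f$ with $D(f)\le1$. Taking the odd part of a quasimorphism preserves its homogenisation and does not increase its defect. So (F1) and (F5) give
$$|V(w^k)-4k\operatorname{scl}(w)|\le1.$$
It therefore suffices to approximate $V$.

There is an integer $A$ such that every such $f$, after subtracting a homomorphism, satisfies $|f(\gamma)|\le A|\gamma|$. Indeed, the values of $f$ on the generators satisfy the finitely many abelianised relations up to bounded error. So they lie at bounded distance from an exact solution.

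For $R\ge|w|$, let $V_R(w)$ be the maximum of $f(w)$ over odd functions $f\colon B_R\to\mathbb R$ such that $|f(\gamma)|\le A|\gamma|$ and
$$|f(\gamma)+f(\gamma')-f(\gamma\gamma')|\le1\qquad\text{whenever }\gamma,\gamma',\gamma\gamma'\in B_R.$$
This is a finite rational linear program. It can be written down because the word problem is solvable. Clearly $V(w)\le V_R(w)\le A|w|$. Theorem C follows from the next estimate, with an integer value of $C$ built into the algorithm for $G$.

**Proposition 10.** *For $R\ge\max(C,|w|)$ we have $V_R(w)\le V(w)+C(|w|+1)^2R^{-1/2}$.*

*Proof.* Put $\varepsilon=R^{-1/2}$. Take an optimal $f$, extend it by zero outside $B_R$, and write $f(x,y)=f(x^{-1}y)$. We turn $f$ into a quasimorphism by cutting geodesics at sparse random points.

**Weights.** By work of Mineyev and of Nica–Špakula (see [NS, Sections 4 and 6]), $G$ has an invariant, roughly geodesic metric, quasi-isometric to $d$, whose Gromov product satisfies, after rescaling,
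$$e^{-(x|y)_o}\le e^{-(x|z)_o}+e^{-(z|y)_o}.$$
This metric is hyperbolic. By stability of quasigeodesics,
$$C^{-1}d(o,[x,y])-C\le(x|y)_o\le C\,d(o,[x,y])+C.$$

Choose $\delta$ such that every word-geodesic triangle $xyz$ has a *centre* $c\in G$ for which each side, such as $[x,y]$, is within Hausdorff distance $\delta$ of $[x,c]\cup[c,y]$. Choose $\kappa>0$ such that $e^{-(x|y)_o}\ge2\kappa$ whenever $d(o,[x,y])\le\delta$. Put
$$p_{xy}(o)=\max\{e^{-(x|y)_o}-\kappa,\ 0\}.$$
These weights are $G$-invariant and symmetric in $x,y$. They vanish outside the $K$-neighbourhood of $[x,y]$, for a constant $K\ge1$. Moreover,
$$
|p_{xy}(o)-p_{xz}(o)|\le e^{-(y|z)_o}\le Ce^{-d(o,[y,z])/C}. \tag{6}
$$

**Random marks.** Let $U_o$, for $o\in G$, be independent and uniform on $[0,1]$. Call $o$ a *mark* for $\{x,y\}$ if $U_o<\varepsilon p_{xy}(o)$, and $U_{o'}>\varepsilon$ for every $o'\ne o$ within distance $6K$ of $o$.

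Marks lie within $K$ of $[x,y]$ and are more than $6K$ apart. So their order by distance from $x$ is the reverse of their order by distance from $y$. List them in the first order as $o_1,\dots,o_k$, put $o_0=x$ and $o_{k+1}=y$, and define
$$
F(x,y)=\sum_{i=0}^kf(o_i,o_{i+1}),\qquad \psi(x^{-1}y)=\mathbb E\,F(x,y).
$$
By invariance, $\psi$ is well defined, and it is odd.

The pair $\{1,w\}$ has a mark with probability at most $C\varepsilon(|w|+1)$. The path through its marks always has length at most $C(|w|+1)$. Hence
$$
|\psi(w)-f(w)|\le C\varepsilon(|w|+1)^2. \tag{7}
$$

**The defect.** Fix a triangle $xyz$ with centre $c$. All possible marks of its sides lie within $K+\delta$ of the three *legs* $[c,x]$, $[c,y]$, $[c,z]$. In particular, at most $C$ possible marks lie at any given distance from $c$.

For a large constant $C_0$, each possible mark $o$ with $d(o,c)>C_0$ is within $K+\delta$ of exactly one leg. If this leg is $[c,x]$, then $d(o,[y,z])\ge d(o,c)-C>K$, so $o$ is not a mark for $\{y,z\}$.

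Call a mark *bad* if it lies within $C_0$ of $c$, or if it is a mark for exactly one side. By (6), a point $o$ is bad with probability at most $C\varepsilon e^{-d(o,c)/C}$. So the number $b$ of bad marks satisfies $\mathbb Eb\le C\varepsilon$.

A *triangle term* is an expression $f(u,v)+f(v,v')+f(v',u)$. Delete the bad marks from the three paths, one at a time. Each deletion changes
$$\Sigma=F(x,y)+F(y,z)+F(z,x)$$
by one triangle term. Afterwards the two paths along each leg have the same marks in the same order. Their contributions cancel, leaving one central triangle term. Thus $\Sigma$ is a sum of at most $1+3b$ triangle terms.

We must bound the sizes of these triangles. Fix a large constant $C_1$, and let $\Delta$ be the least integer $r\ge C_1$ such that:

* all bad marks lie within $r$ of $c$;
* each leg longer than $3r$ contains a point, at distance between $2r$ and $3r$ from $c$, which is a mark for both adjacent sides.

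All our triangle terms have their vertices between these common marks, where a corner replaces the common mark on a short leg. So their vertices lie within $4\Delta$ of $c$. Also $b\le C\Delta$.

For small $\varepsilon$, each point of a leg is a mark for both adjacent sides with probability at least $\kappa\varepsilon/2$. These events are independent for points more than $12K$ apart. Together with the estimate for bad marks, this gives
$$\mathbb P(\Delta>r)\le Ce^{-\varepsilon r/C},$$
uniformly in $x,y,z$.

Each triangle term has absolute value at most $1$ if $8\Delta\le R$, and at most $24A\Delta$ in any case. Since $R=\varepsilon^{-2}$,
$$
\mathbb E|\Sigma|\le1+3\,\mathbb Eb+C\,\mathbb E\big[\Delta^2\,\mathbf 1_{8\Delta>R}\big]\le1+C\varepsilon.
$$
So $D(\psi)\le1+C\varepsilon$, and therefore $\psi(w)\le(1+C\varepsilon)V(w)$. Combining this with (7) and $V(w)\le A|w|$ proves the proposition. ∎
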